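\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\hh}{\tfrac12}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Unconditional extreme values for $S_n(\sigma,t)$ in the critical strip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{11M06, 11M26}
\keywords{Riemann zeta function, argument, resonance method, zero-density estimates}

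\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{abstract}
Let $S_n(\sigma,t)$ be the $n$-th iterated integral of $\frac1\pi\arg\zeta(\sigma+it)$. Under the Riemann hypothesis, Chirre found values of $|S_n(\sigma,t)|$ of Bondarenko--Seip size with $T^\beta\le t\le T$, when $0\le\sigma-\frac12\le1/\log\log T$. We prove such a bound with no hypothesis, uniformly for $\frac12\le\sigma\le1$, and in all but an arbitrarily small proportion of the dyadic intervals. Large positive values are obtained for every $n$. Large negative values are obtained for $n=0,1$, and for $n\ge2$ after subtracting an explicit sum over the zeros to the right of $\sigma$. Near the critical line, and for $\beta\ge\frac34$, the bound holds on $[T^\beta,T]$ with any constant smaller than $\sqrt{2(1-\beta)}/\pi$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to remove the Riemann hypothesis (RH) from the main theorem of Chirre \cite{C} on the iterated integrals of the argument of the Riemann zeta function, and to strengthen its conclusion. The key ingredient is a zero-density estimate in which the heights are weighted by an arbitrary resonator with few terms.

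\subsection{Background}
If $t\neq0$ is not the ordinate of a zero, we define $\log\zeta(\sigma+it)$ by horizontal continuation from $\sigma=+\infty$. The ordinates of the zeros play no role and are left out of all suprema. For $\hh\le\sigma\le1$ put $S_0(\sigma,t)=S_0^*(\sigma,t)=\frac1\pi\im\log\zeta(\sigma+it)$, and for $n\ge1$ put
\begin{align*}
S_n^*(\sigma,t)&=\frac1\pi\im\bigg\{\frac{i^n}{(n-1)!}\int_\sigma^\infty(v-\sigma)^{n-1}\log\zeta(v+it)\dd v\bigg\},\\
S_n(\sigma,t)&=\int_0^tS_{n-1}(\sigma,u)\dd u+\delta_{n,\sigma}\qquad(t>0).
\end{align*}
Here $\delta_{n,\sigma}=\lim_{t\to0^+}S_n^*(\sigma,t)$, which is the normalization of \cite{C}. The two functions differ by a sum over the zeros $\rho$ with $\re\rho>\sigma$ (see Lemma \ref{lem:dec}). In particular,
\begin{equation}\label{eq:equal}
S_n(\sigma,t)=S_n^*(\sigma,t)\quad\text{if $n\le1$, or if $\zeta(s)\ne0$ for $\re s>\sigma$.}
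\end{equation}
We write $S_n(t)=S_n(\hh,t)$ and $S(t)=S_0(t)$, and we denote the $j$-th iterated logarithm by $\log_j$.

\subsection{Behavior on the critical line}
Let
$$
\Psi_n(t)=\frac{(\log t\,\log_3t)^{1/2}}{(\log_2t)^{n+1/2}}.
$$
Under RH, Montgomery \cite{M} showed that $S(t)=\Omega_\pm((\log t/\log_2t)^{1/2})$. Still under RH, Bondarenko and Seip \cite{BS} reached the order $\Psi_n(t)$ for $|S(t)|$ and for $S_1(t)$, and Chirre \cite{C} did so for $|S_n(t)|$ with any $n$. The signs were then treated by Chirre and Mahatab \cite{CM1,CM2} and by Zhao \cite{Z}. As a result, RH is known to imply $S_n(t)=\Omega_\pm(\Psi_n(t))$ for all $n\ge0$.

Without RH, Tsang \cite{T,T2} proved
$$
S(t)=\Omega_\pm\bigg(\frac{(\log t)^{1/3}}{(\log_2t)^{1/3}}\bigg),\qquad
S_1(t)=\Omega_+\bigg(\frac{(\log t)^{1/2}}{(\log_2t)^{3/2}}\bigg),\qquad
S_1(t)=\Omega_-\bigg(\frac{(\log t)^{1/3}}{(\log_2t)^{4/3}}\bigg).
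$$
Dobner \cite{D} recovered the first of these by the resonance method, and Inoue \cite{I} obtained $S_n^*(\hh,t)=\Omega_\pm((\log t)^{n/(2n+1)-o(1)})$ for $n\ge1$. For $n\ge3$, a formula of Fujii \cite{F} shows that a zero off the critical line makes $S_n(t)$ very large. Conditional $\Omega_+$ results for these $n$ therefore hold unconditionally; see \cite{CM2}.

\subsection{Behavior in the critical strip}
For fixed $\hh<\sigma<1$, Montgomery \cite{M} found values of $\pm S_0(\sigma,t)$ of order $(\log t)^{1-\sigma}(\log_2t)^{-\sigma}$. Recent work on fixed $\sigma$ can be found in \cite{I,J,YZ}. Close to the critical line the following is known.

\begin{theorem}[Chirre \cite{C}]\label{thm:C}
Assume RH, and fix $n\ge0$ and $0\le\beta<1$. For large $T$ and $\hh\le\sigma\le\hh+1/\log_2T$,
$$
\sup_{T^\beta\le t\le T}|S_n(\sigma,t)|\gg_{n,\beta}\frac{(\log T)^{1-\sigma}(\log_3T)^{\sigma}}{(\log_2T)^{\sigma+n}}.
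$$
The absolute value can be dropped when $n\equiv1\pmod4$.
\end{theorem}

Zhao \cite{Z} remarks that his method gives both signs in this range, again under RH. To state our results, we set throughout the paper
$$
L=\log_2T,\qquad y=\log T\log_2T,\qquad\Delta=\log\frac1{\sigma-\frac12+\frac1L},
$$
and
$$
E_n=\frac{(\log T)^{1-\sigma}}{(\log_2T)^{\sigma+n}},\qquad V_n=\sqrt\Delta\,\sum_{p\le y}\frac1{p^\sigma(\log p)^n}.
$$
For large $T$ we have $\hh\le\Delta\le\log_3T$. Moreover $V_n\sim\sqrt\Delta\,E_n/(1-\sigma)$ if $\sigma\le1-1/\log_3T$ (see Lemma \ref{lem:primes}). The symbol $\cS(t)$ stands for any one of the three functions
$$
S_n(\sigma,t),\qquad S_n^*(\sigma,t),\qquad-S_n^*(\sigma,t).
$$
In the cases listed in \eqref{eq:equal}, and so for every $n$ under RH, these are simply $\pm S_n(\sigma,t)$. Our main result is the following. It is unconditional, as is everything proved below.

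\begin{theorem}\label{thm:main}
For each $n\ge0$ there is $c_n>0$ with the following property. Let $0<\varepsilon\le1$, $T\ge T_0(n,\varepsilon)$ and $\hh\le\sigma\le1$. Then
$$
\sup_{X\le t\le2X}\cS(t)\ge c_n\sqrt\varepsilon\,V_n
$$
for all $X\in\{1,2,4,8,\dots\}$ with $X\le T$, apart from at most $\varepsilon\log T$ exceptions.
\end{theorem}

The interval $[T^\beta,T]$ contains more than $(1-\beta)\log T$ of these dyadic intervals. Hence
$$
\sup_{T^\beta\le t\le T}\cS(t)\ge c_n\sqrt{1-\beta}\;V_n\qquad(\hh\le\sigma\le1).
$$
In the range of Theorem \ref{thm:C} we have $\sqrt\Delta\sim(\log_3T)^\sigma$, so that theorem holds without RH and without the absolute value, for every $n$. The factor $\sqrt\Delta$ describes the passage from the order of Bondarenko and Seip to that of Montgomery. The same factor occurs for $\log|\zeta(\sigma+it)|$ in \cite{BS3}.

Near the critical line we also obtain an explicit constant.

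\begin{theorem}\label{thm:const}
Fix $n\ge0$, $\frac34\le\beta<1$ and $0<c<\sqrt{2(1-\beta)}$. There is $\sigma_0>\hh$ such that, for large $T$ and uniformly for $\hh\le\sigma\le\sigma_0$,
$$
\sup_{T^\beta\le t\le T}\cS(t)\ge\frac c\pi\,\sqrt\Delta\,\frac{(\log T)^{1-\sigma}}{(\log_2T)^{\sigma+n}}.
$$
\end{theorem}

The number $\sqrt{2(1-\beta)}$ is the constant that de la Bret\`eche and Tenenbaum \cite{BT} obtained for $\log|\zeta(\hh+it)|$.

\begin{corollary}\label{cor}
For every $n\ge0$ we have
$$
\limsup_{t\to\infty}\frac{S_n(t)}{\Psi_n(t)}\ge\frac1{\pi\sqrt2}.
$$
The inequality
$$
\liminf_{t\to\infty}\frac{S_n(t)}{\Psi_n(t)}\le-\frac1{\pi\sqrt2}
$$
holds for $n=0$ and $n=1$, follows from RH for $n=2$, and is equivalent to RH for each $n\ge3$.
\end{corollary}

We do not improve on the order $\Psi_n(t)$, which is probably not the true one: Farmer, Gonek and Hughes \cite{FGH} predict the order $(\log t\log_2t)^{1/2}$ for $S(t)$. We are also unable to remove the exceptional intervals from Theorem \ref{thm:main}.

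\subsection{Strategy outline}
We use the resonance method of Soundararajan \cite{S}, with long resonators as in \cite{A,BS2,BS}. The argument has four steps.

\subsubsection{Step 1: Some results for $S_n(\sigma,t)$}
The convolution formula of Selberg and Tsang bounds $\cS$ from below by a short sum over primes. Zeros within $(\log T)^{-1/4-\eta}$ of the critical line, for any fixed $\eta>0$, contribute less than the main term. The sign is selected by modulating a non-negative kernel, an idea of Montgomery \cite{M} that is also used in \cite{CM1,J,Z}.

\subsubsection{Step 2: A weighted zero-density estimate}
We must show that the resonator gives little mass to the ordinates of the remaining zeros. Its frequencies are logarithms of rationals of very large height, so the off-diagonal terms of a twisted moment cannot be evaluated. We bound them by a Schur test which uses only the \emph{number} of frequencies. The test weights resemble those in upper bounds for GCD sums, as in \cite{ABS}.

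\subsubsection{Step 3: The resonator}
The weights on the primes are essentially those of Bondarenko and Seip. Each prime may enter the numerator or the denominator, which reproduces the gain of $\sqrt2$ in \cite{BT}. We then pass to a Perron eigenvector, as is done for the linear programming bound in coding theory \cite{NS}. This produces a cosine polynomial with non-negative coefficients (compare \cite{AMM}), and such a polynomial has positive mean on most dyadic intervals.

\subsubsection{Step 4: Proof of the theorems}
We average the sum over primes against the resonator and discard the heights excluded in Step 2.

\smallskip

Our Fourier transform is $\widehat F(\xi)=\int_\R F(x)e^{-i\xi x}\dd x$. We fix an even smooth function $\varphi$, positive on $(-\hh,\hh)$ and zero elsewhere, with $\int\varphi^2=1$, and we put
$$
w=\widehat\varphi^{\,2}/2\pi,\qquad\text{so that}\qquad\widehat w=\varphi*\varphi .
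$$
Then $w\ge0$ on $\R$ and $w\gg1$ on $[-2,2]$. The function $\widehat w$ is positive on $(-1,1)$ and zero elsewhere, and $\widehat w\le\widehat w(0)=1$. Non-trivial zeros $\rho$ are counted with multiplicity, and $\gamma=\im\rho$. Implied constants may depend on $n$, and all estimates are uniform in $\sigma$.

\section{Some results for $S_n(\sigma,t)$}

\subsection{Preliminary estimates}
There are $O(\log(|t|+2))$ zeros with $|\gamma-t|\le1$. By \cite[Theorem 9.6(B)]{Ti} we also have
\begin{equation}\label{eq:triv}
S_n^*(\sigma,t)\ll\log(|t|+2),\qquad\int_{1/2}^\infty v^{n}|\log\zeta(v+it)|\dd v\ll\log(|t|+2).
\end{equation}
The next identity is due to Fujii \cite{F} for $\sigma=\hh$; for general $\sigma$ see \cite{I}.

\begin{lemma}\label{lem:dec}
For $t>0$ we have $S_n(\sigma,t)=S_n^*(\sigma,t)+Z_n(\sigma,t)$, where
$$
Z_n(\sigma,t)=\frac2{n!}\sum_{\substack{0<\gamma<t\\ \re\rho>\sigma}}\Big\{(t-\gamma)^n-\re\big(t-\gamma+i(\re\rho-\sigma)\big)^n\Big\}.
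$$
Here $Z_0=Z_1=0$. For $n\ge2$ there is $C_n$ such that each term with $t-\gamma\ge C_n$ is positive and $\gg(\re\rho-\sigma)^2(t-\gamma)^{n-2}$, while each other term is $O((\re\rho-\sigma)^2)$.
\end{lemma}

\begin{proof}
Let $n\ge1$. Between ordinates we have $\partial_tS_n^*=S_{n-1}^*$ and $\partial_tZ_n=Z_{n-1}$. When $t$ crosses $\gamma$, a zero $\rho$ with $\re\rho>\sigma$ adds $2\pi i$ to $\log\zeta(v+it)$ for $v<\re\rho$. It therefore adds $2\re(i^n)(\re\rho-\sigma)^n/n!$ to $S_n^*$, and it adds the opposite amount to $Z_n$. Thus $S_n^*+Z_n$ is continuous, and the identity follows by induction. The other claims follow from the binomial theorem.
\end{proof}

\begin{lemma}\label{lem:primes}
Let $T\to\infty$.
\begin{enumerate}[(i)]
\item If $\hh\le\sigma\le1-1/\log_3T$, then $E_n/L\to\infty$, and for fixed $0<\kappa\le1$,
$$
\sum_{\log p\le L-\sqrt L}\frac1{p^\sigma(\log p)^n}=o(E_n),\qquad\sum_{p\le\kappa y}\frac1{p^\sigma(\log p)^n}\sim\frac{\kappa^{1-\sigma}}{1-\sigma}E_n.
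$$
\item If $1-1/\log_3T\le\sigma\le1$, then $V_n\ll\sum_{p\le y/L^2}p^{-\sigma}(\log p)^{-n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we have $(\log T)^{1-\sigma}\ge e^{L/\log L}$, which gives the first claim. Writing $p^{-\sigma}=p^{1-\sigma}/p$, we see that the first sum is $\ll(\log T)^{1-\sigma}e^{-\sqrt L/\log L}\log L$. For the remaining primes $\log p\sim L$, and the prime number theorem applies.

In (ii) we have $\Delta\le1$, and $p^{1-\sigma}$ varies by a factor at most $e^4$ on $(y/L^4,y]$. By Mertens' theorem, the intervals $(y/L^4,y/L^2]$ and $(y/L^2,y]$ therefore make comparable contributions to $V_n$.
\end{proof}

\subsection{Convolution formula}
Choose $\theta\in\R$ with $e^{-i\theta}=-i^{n-1}$ if $\cS=-S_n^*$, and with $e^{-i\theta}=i^{n-1}$ in the other two cases. Fix an integer $M\ge2$ and a number $0<\alpha\le\hh$. The kernel $K$ will be one of
$$
K_1(u)=\alpha L\,w(\alpha Lu)\sum_{|j|<M}\Big(1-\frac{|j|}M\Big)e^{ij(Lu+\theta)},\qquad K_2(u)=2L\,w(2Lu).
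$$
Both are non-negative on $\R$, the sum being a Fej\'er kernel. Their Fourier transforms are
\begin{equation}\label{eq:Khat}
\widehat{K_1}(\xi)=\sum_{|j|<M}\Big(1-\frac{|j|}M\Big)e^{ij\theta}\,\widehat w\Big(\frac{\xi-jL}{\alpha L}\Big),\qquad\widehat{K_2}(\xi)=\widehat w\Big(\frac\xi{2L}\Big).
\end{equation}
So $\int K=1$, $|\widehat K|\le1$, and $\widehat K$ vanishes outside $[-ML,ML]$. Moreover $K$ is entire, and for every $A>0$,
\begin{equation}\label{eq:Kbound}
|K(z)|+|K'(z)|\ll_{A,M,\alpha}L^2e^{ML|\im z|}(1+|z|)^{-A}.
\end{equation}
We associate with $K$ the finite sum
$$
D(t)=\re\bigg\{e^{-i\theta}\sum_{m\ge2}\frac{\Lambda(m)\widehat K(\log m)}{m^{\sigma+it}(\log m)^{n+1}}\bigg\}.
$$

\begin{proposition}\label{prop:conv}
Let $0<\delta\le1/L$ and $3\log T\le t\le2T$. Suppose that no zero satisfies both $\re\rho>\hh+\delta$ and $|\gamma-t|\le2\log T$. Then
$$
\pi\sup_{|u|\le\log T}\cS(t+u)\ge D(t)-O_{M,\alpha}(\mathcal E),\qquad\text{where}\quad\mathcal E=\frac1{\log T}+\one_{\sigma<\frac12+\delta}\,\delta^2L^2\log T.
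$$
\end{proposition}

\begin{proof}
For $\hh\le v\le1$, the unconditional formula of Selberg and Tsang \cite[Lemma 5]{T} reads
\begin{align*}
\int_\R\log\zeta(v+i(t+u))K(u)\dd u
&=\sum_{m\ge2}\frac{\Lambda(m)\widehat K(\log m)}{m^{v+it}\log m}+2\pi\sum_{\re\rho>v}\int_0^{\re\rho-v}K(\gamma-t-ix)\dd x\\
&\quad+O\Big(\max_{0\le x\le1/2}|K(-t-ix)|\Big).
\end{align*}
It is obtained by moving the integral to $\im u=v-2$; the last two terms come from the branch cuts at the zeros and at the pole. For $v>1$ the formula holds without these two terms.

By \eqref{eq:Kbound} with $A$ large, the pole and the zeros with $|\gamma-t|>2\log T$ contribute $O(1/\log T)$. The other zeros occur only if $v<\hh+\delta$. For them $0\le x\le\delta\le1/L$, and so
$$
K(\gamma-t-ix)=K(\gamma-t)+O\big(\delta L^2(1+|\gamma-t|)^{-2}\big).
$$
Their total contribution is thus $O(\delta L^2\log T)$. Since $K$ is real on $\R$, its imaginary part is $O(\delta^2L^2\log T)$.

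If $n=0$, we take imaginary parts at $v=\sigma$. If $n\ge1$, we integrate against $(v-\sigma)^{n-1}/(n-1)!$ over $v\ge\sigma$, as \eqref{eq:triv} allows. The nearby zeros then affect a range of $v$ of length at most $\delta$. In both cases,
$$
\pm\pi\int_\R S_n^*(\sigma,t+u)K(u)\dd u=D(t)+O(\mathcal E),
$$
with the sign determined by $e^{-i\theta}=\pm i^{n-1}$. By \eqref{eq:triv} and \eqref{eq:Kbound}, replacing $K(u)\dd u$ by its normalized restriction to $|u|\le\log T$ costs $O(1/\log T)$. This proves the result for $\pm S_n^*$. Finally, Lemma \ref{lem:dec} and the hypothesis on the zeros give $Z_n(\sigma,t+u)\ge-O(\mathcal E)$ for $|u|\le\log T$, which proves it for $S_n$.
\end{proof}

For $K=K_1$ the main part of $D(t)$ is a multiple of
\begin{equation}\label{eq:f}
f(t)=\sum_pb_p\cos(t\log p),\qquad b_p=\frac1{p^\sigma(\log p)^n}\,\widehat w\Big(\frac{\log p-L}{\alpha L}\Big)\ge0.
\end{equation}
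Indeed, let $\sigma\le1-1/\log_3T$. The higher prime powers contribute $O_M(\log L)$ to $D(t)$, and the term $j=0$ of \eqref{eq:Khat} involves only primes with $\log p\le L/2$. By Lemma \ref{lem:primes}(i) we get, uniformly in $t$,
\begin{equation}\label{eq:D}
D(t)=\Big(1-\frac1M\Big)f(t)+\re\sum_{(\log T)^{2-\alpha}<p\le(\log T)^M}\frac{e^{-i\theta}\widehat{K_1}(\log p)}{p^{\sigma+it}(\log p)^n}+o(E_n).
\end{equation}
The sum in the middle vanishes when $M=2$.

\section{A weighted zero-density estimate}

In this section $0<\tau<\frac14$ is fixed, $U$ is large, and $I_j=[j/U,(j+1)/U)$ for $j\in\Z$. We call a probability measure $\nu$ on $\R$ \emph{$(U,\tau)$-sparse} if
$$
\dd\nu(t)=\frac1{2\pi}|\widehat F(t)|^2\dd t,
$$
where $F\in L^2(\R)$ vanishes outside a union of at most $U^\tau$ intervals $I_j$. By Plancherel's theorem $\|F\|_2=1$, and for every finite sum
\begin{equation}\label{eq:planch}
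\int_\R\Big|\sum_mc_mm^{-it}\Big|^2\dd\nu(t)=\Big\|\sum_mc_mF(\cdot-\log m)\Big\|_2^2.
\end{equation}

We will use the following example. Let $R(t)=\sum_{k=1}^Nr_ke^{-i\xi_kt}$ be non-zero, with arbitrary $r_k\in\mathbb C$ and $\xi_k\in\R$. Let $\nu_{R,U}$ be the probability measure proportional to $|R(t)|^2w(t/U)\dd t$. It corresponds to a multiple of $\sum_kr_k\varphi(U(x-\xi_k))$, so it is $(U,\tau)$-sparse if $2N\le U^\tau$.

\subsection{A Schur test}
For $q=a/b\in\Q_{>0}$ in lowest terms, let $H(q)=ab$, and let $\ell(q)$ be the number of prime factors of $ab$ counted with multiplicity. Note that $H(qq')\le H(q)H(q')$. We write $*$ for convolution on the multiplicative group $\Q_{>0}$.

If $q\neq q'$ and $H(q),H(q')\le Y$, then $q/q'$ has numerator or denominator at most $Y$, and so $|\log q-\log q'|\ge1/(2Y)$. Summing over dyadic ranges of $H(q)$, we find for all $x\in\R$ and $1\le Y_1\le Y_2$ that
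\begin{equation}\label{eq:count}
\sum_{\substack{Y_1<H(q)\le Y_2\\|\log q-x|\le1/U}}H(q)^{-1/2}\ll Y_1^{-1/2}+\frac{Y_2^{1/2}}U.
\end{equation}

\begin{lemma}\label{lem:schur}
Let $\psi,g,h:\Q_{>0}\to[0,\infty)$ have finite support, with $\psi(1/q)=\psi(q)$ and $g(1)=1$. Suppose that $B\ge0$ and $N\ge1$ satisfy
$$
\psi*g\le Bg+h,\qquad\sup_{x\in\R}\sum_{|\log q-x|\le1/U}h(q)\le\frac1N.
$$
If $F_1,F_2\in L^2(\R)$ vanish outside $\bigcup_{j\in\cJ}I_j$, where $|\cJ|\le N$, then
$$
\sum_q\psi(q)\int_\R|F_1(x-\log q)F_2(x)|\dd x\ll(B+1)\|F_1\|_2\|F_2\|_2,
$$
with an absolute implied constant.
\end{lemma}

\begin{proof}
Consider the symmetric matrix with non-negative entries
$$
A_{jk}=\sum_{q:\,|j-k-U\log q|\le1}\psi(q)\qquad(j,k\in\cJ),
$$
and let $\lambda$ be its largest eigenvalue. By the Perron--Frobenius theorem, $\lambda$ is the norm of the matrix and has an eigenvector $(v_j)$ with $0\le v_j\le1$ and $v_{j_0}=1$ for some $j_0$. By the Cauchy--Schwarz inequality, the sum to be estimated is at most
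$$
\sum_{j,k\in\cJ}A_{jk}\|F_2\|_{L^2(I_j)}\|F_1\|_{L^2(I_k)}\le\lambda\|F_1\|_2\|F_2\|_2.
$$

To bound $\lambda$, define
$$
G(x)=\sum_qg(q)e^{-|x-j_0-U\log q|}.
$$
Then $G(j_0)\ge1$ and $G(x)\le e^{|x-x'|}G(x')$. For each $j\in\cJ$ it follows that
\begin{align*}
\sum_{k\in\cJ}A_{jk}G(k)&\le3e\sum_q\psi(q)G(j-U\log q)\\
&=3e\sum_q(\psi*g)(q)e^{-|j-j_0-U\log q|}\ll BG(j)+\frac1N.
\end{align*}
Multiply by $v_j$ and sum over $j\in\cJ$. With $\Sigma=\sum_jv_jG(j)$, this gives $\lambda\Sigma\ll B\Sigma+1$. Since $\Sigma\ge G(j_0)\ge1$, we conclude that $\lambda\ll B+1$.
\end{proof}

\subsection{Two mean value estimates}
In both applications of the lemma, $\Gamma$ is the subgroup of $\Q_{>0}$ generated by a finite set of primes, and
$$
g_J(q)=J^{\ell(q)}H(q)^{-1/2}\,\one_\Gamma(q)\qquad(J\ge1).
$$

\begin{proposition}\label{prop:mean}
There is $\eta=\eta(\tau)\in(0,\frac1{10})$ such that, for large $U$, every $(U,\tau)$-sparse $\nu$ and all $|a_m|\le1$,
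$$
\int_\R\bigg|\sum_{m\le U^{3/4}}\frac{a_m}{m^{1/2+it}}\bigg|^2\dd\nu(t)\le\exp\big((\log U)^{3/4-\eta}\big).
$$
\end{proposition}

\begin{proof}
Put $z=(\log U)^{3/2-4\eta}$, and let $\Gamma$ be generated by the primes in $(z,U]$. On the right-hand side of \eqref{eq:planch}, replace $a_m$ by $1$ and $F$ by $|F|$. Write $m=m_1m_2$, where $m_1$ has all its prime factors at most $z$ and $m_2\in\Gamma$. Apply the triangle inequality to the sum over $m_1$, then expand the square and extract greatest common divisors. This bounds the integral by
\begin{equation}\label{eq:red}
(1+\log U)\prod_{p\le z}\big(1-p^{-1/2}\big)^{-2}\sum_{H(q)\le U^{3/2}}g_1(q)\int_\R|F(x-\log q)F(x)|\dd x.
\end{equation}
The factor in front of the sum is $\exp(O(\sqrt z))=\exp(O((\log U)^{3/4-2\eta}))$.

We use Lemma \ref{lem:schur} twice, with $N=U^\tau$. First take $\psi=h=g_1\one_{U^{1/2}<H\le U^{3/2}}$, $g=\one_{\{1\}}$ and $B=0$. By \eqref{eq:count} the local sums of $h$ are $O(U^{-1/4})$. So the terms with $H(q)>U^{1/2}$ contribute $O(1)$ to the sum in \eqref{eq:red}.

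For the other terms we need a convolution estimate. Let $1\le J\le z/2$ and $q\in\Gamma$. The ratio $(g_1*g_J)(q)/g_J(q)$ is a product over the primes $z<p\le U$. If $p^v\,\|\,H(q)$ with $v\ge0$, the factor at $p$ is
$$
\sum_{k\in\Z}p^{-|k|/2}\Big(\frac J{\sqrt p}\Big)^{|v-k|-v}
=\sum_{k=0}^vJ^{-k}+(1+J^{-v})\sum_{k\ge1}\Big(\frac Jp\Big)^k
\le\Big(1+\frac{4J}p\Big)\sum_{k=0}^vJ^{-k}.
$$
Hence
\begin{equation}\label{eq:gconv}
(g_1*g_J)(q)\le g_J(q)\,e^{O(J\log_2U)}\prod_{p^v\|H(q)}\ \sum_{k=0}^vJ^{-k}.
\end{equation}

Now choose $J=(\log U)^{1/4+2\eta}$, so that $J=z^a$ with $a=\frac16+O(\eta)$. Set
$$
\psi=g_1\one_{H\le U^{1/2}},\qquad g=g_J\one_{H\le U^{3/4}},\qquad h=(\psi*g)\one_{H>U^{3/4}}.
$$
If $q\in\Gamma$ and $H(q)\le U^{3/4}$, then the product in \eqref{eq:gconv} has at most $\log U$ factors, each at most $1+2/J$. Therefore $\psi*g\le Bg+h$ with
$$
B=\exp\Big(O\Big(J\log_2U+\frac{\log U}J\Big)\Big)=\exp\big(O((\log U)^{3/4-2\eta})\big).
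$$

The function $h$ is supported on $U^{3/4}<H(q)\le U^{5/4}$. On $\Gamma$ we have $J^{\ell(q)}\le H(q)^a$, whence $g\le U^{3a/4}g_1$. Using \eqref{eq:gconv} with $J=1$ and the divisor bound, we get
$$
h(q)\le U^{3a/4}(g_1*g_1)(q)\le U^{3a/4+o(1)}H(q)^{-1/2}
$$
on this support. By \eqref{eq:count}, the local sums of $h$ are at most
$$
U^{3a/4-3/8+o(1)}=U^{-1/4+O(\eta)+o(1)},
$$
which is less than $U^{-\tau}$ if $\eta$ is small enough. By Lemma \ref{lem:schur}, the terms with $H(q)\le U^{1/2}$ contribute $O(B+1)$ to the sum in \eqref{eq:red}. The result follows.
\end{proof}

The second estimate is needed only for the constant in Theorem \ref{thm:const}.

\begin{proposition}\label{prop:largeprimes}
There is $\alpha=\alpha(\tau)\in(0,\hh]$ such that, for fixed $M\ge2$, every $(U,\tau)$-sparse $\nu$ and all $|a_p|\le1$,
$$
\int_\R\bigg|\sum_{(\log U)^{2-\alpha}<p\le(\log U)^{M+1}}\frac{a_p}{p^{1/2+it}}\bigg|^2\dd\nu(t)\ll_{M,\tau}\frac{\log U}{\log_2U}.
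$$
\end{proposition}

\begin{proof}
Choose $\alpha$ so that $a=1/(4-2\alpha)$ satisfies $a+\tau<\hh$. In this proof $p$ runs over the primes in the sum, and $\Gamma$ is the group they generate. Let $\psi(p)=\psi(1/p)=p^{-1/2}$, and let $\psi=0$ elsewhere. Put $F_2=\sum_pa_pp^{-1/2}F(\cdot-\log p)$. The integral equals
$$
\|F_2\|_2^2\le\sum_q\psi(q)\int_\R|F(x-\log q)F_2(x)|\dd x.
$$
Both $F$ and $F_2$ vanish outside a union of $N\le U^{\tau+o(1)}$ intervals $I_j$.

Let $J=(\log U/\log_2U)^{1/2}$. If $q\in\Gamma$ and $H(q)\le U^2$, then $\ell(q)\le2J^2$, and so
$$
\frac{(\psi*g_J)(q)}{g_J(q)}\le\sum_p\frac{2J}p+\sum_{p\mid H(q)}\frac1J\le B
$$
for some $B\ll_MJ$. We may therefore take $g=g_J\one_{H\le U}$ and $h=Bg_J\one_{U<H\le U(\log U)^{M+1}}$. Since $J\le p^a$ for every $p$, we have $g_J(q)\le H(q)^{a-1/2}$. By \eqref{eq:count}, the local sums of $h$ are at most $U^{a-1/2+o(1)}\le1/N$. Lemma \ref{lem:schur} now gives $\|F_2\|_2^2\ll_MJ\|F_2\|_2$, as required.
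\end{proof}

\subsection{Zeros off the critical line}

\begin{proposition}\label{prop:zeros}
Let $\eta$ be as in Proposition \ref{prop:mean}, and let $\delta=(\log U)^{-1/4-\eta/2}$. Let $\cB$ be the set of $t\in[U^{1/2},U^{5/4}]$ for which some zero satisfies $\re\rho>\hh+\delta$ and $|\gamma-t|\le(\log U)^2$. For large $U$ and every $(U,\tau)$-sparse $\nu$,
$$
\nu(\cB)\le\exp\big(-\sqrt{\log U}\,\big).
$$
\end{proposition}

\begin{proof}
We detect zeros with a mollifier, in the classical way. Let $Y=U^{1/2}$ and $Q(s)=\sum_{m\le Y}\mu(m)m^{-s}$. Fix a smooth function $W$ equal to $1$ on $[0,\hh]$ and to $0$ on $[1,\infty)$. Its Mellin transform $\widetilde W(z)$ has a simple pole at $0$ and no other, and $\widetilde W(z)\ll|z|^{-1}(1+|z|)^{-10}$ for $|\re z|\le2$.

Take $t\in\cB$ and a corresponding zero $\rho$. The Dirichlet coefficients of $\zeta Q$ vanish for $1<m\le Y$, so
$$
1=\frac1{2\pi i}\int_{(2)}(\zeta Q)(\rho+z)\,\widetilde W(z)\,Y^z\dd z.
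$$
Move the line of integration to $\re z=\hh-\re\rho$. There is no pole at $z=0$ because $\zeta(\rho)=0$, and the residue at $z=1-\rho$ is $O(1/U)$. Hence
$$
1\ll\frac{U^{-\delta/2}}\delta\int_\R\frac{|(\zeta Q)(\hh+it+iv)|}{(1+|t+v-\gamma|)^{10}}\dd v.
$$
By trivial bounds for $\zeta$ and $Q$, the range $|v|>U$ contributes $o(1)$. Since $|t-\gamma|\le(\log U)^2$, we obtain
\begin{equation}\label{eq:detect}
1\ll U^{-\delta/2}(\log U)^5\int_{-U}^U\frac{|(\zeta Q)(\hh+it+iv)|}{1+v^2}\dd v\qquad(t\in\cB).
\end{equation}

For $|u|\le2U^{5/4}$, the approximate functional equation \cite[Chapter IV]{Ti} and completion of sums give
\begin{align*}
|\zeta(\hh+iu)|&\ll1+\max_{x\le U^{3/4}}\Big|\sum_{m\le x}m^{-1/2-iu}\Big|\\
&\ll1+\int_{-1/2}^{1/2}\min\Big(U,\frac1{|\xi|}\Big)\Big|\sum_{m\le U^{3/4}}e^{2\pi im\xi}m^{-1/2-iu}\Big|\dd\xi.
\end{align*}
Write $\mathcal G=\exp((\log U)^{3/4-\eta})$. By Proposition \ref{prop:mean} and Minkowski's inequality we have, uniformly for $|v|\le U$,
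$$
\int_\cB|\zeta(\hh+it+iv)|^2\dd\nu(t)\ll\mathcal G(\log U)^2,\qquad\int_\cB|Q(\hh+it+iv)|^2\dd\nu(t)\le\mathcal G.
$$
Integrating \eqref{eq:detect} over $\cB$ and using the Cauchy--Schwarz inequality, we find that $\nu(\cB)\ll U^{-\delta/2}(\log U)^6\,\mathcal G$. This suffices, because $U^{-\delta/2}=\exp(-\hh(\log U)^{3/4-\eta/2})$.
\end{proof}

The next statement takes the place of RH in the resonance argument.

\begin{proposition}\label{prop:transfer}
Fix $a,C>0$, and let $T^a\le U\le T$. Let $\omega$ be a probability measure on an interval $[X_1,X_2]\subset[U^{1/2},\min(U^{5/4},2T)]$. Suppose that $\omega\le C\nu$ for some $(U,\tau)$-sparse $\nu$. Then, for either kernel and as $T\to\infty$,
$$
\pi\sup_{X_1-\log T\le t\le X_2+\log T}\cS(t)\ge\int D\dd\omega-o(V_n).
$$
\end{proposition}

\begin{proof}
Let $\delta$ and $\cB$ be as in Proposition \ref{prop:zeros}. We have $D(t)\ll(\log T)^M$ and $\omega(\cB)\le Ce^{-\sqrt{\log U}}$. So some $t\in[X_1,X_2]\setminus\cB$ satisfies $D(t)\ge\int D\dd\omega-o(1)$. Proposition \ref{prop:conv} applies to this $t$, since $2\log T\le(\log U)^2$ and $\delta\le1/L$.

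It remains to compare the errors with $V_n$. We always have $V_n\gg1$. If $\sigma<\hh+\delta$, then $V_n\gg(\log T)^{1/2}L^{-n-1}$, whereas $\delta^2L^2\log T\ll_aL^2(\log T)^{1/2-\eta}$.
\end{proof}

\section{The Resonator}

By a \emph{positive definite polynomial} we mean a finite sum $\sum_{\xi\ge0}c_\xi\cos(\xi t)$ with all $c_\xi\ge0$. In this section $f$ and $b_p$ are as in \eqref{eq:f}, and $\hh\le\sigma\le1-1/\log_3T$.

\subsection{Construction of the resonator}

\begin{lemma}\label{lem:perron}
Let $\cM\subset\Q_{>0}$ be finite and non-empty. Let $r_0:\cM\to[0,\infty)$ satisfy $\sum r_0(q)^2\le1$, and put
$$
\lambda=\sum_pb_p\sum_{q:\ q,\,qp\in\cM}r_0(q)r_0(qp).
$$
Then there is $R(t)=\sum_{q\in\cM}r(q)q^{-it}$, with $r\ge0$ and $\sum r(q)^2=1$, such that $(f-\lambda)|R|^2$ is a positive definite polynomial.
\end{lemma}

\begin{proof}
Consider the symmetric matrix on $\cM$ whose $(q,q')$ entry is $b_p/2$ if $q/q'=p^{\pm1}$, and $0$ otherwise. Testing it on $r_0$ shows that its largest eigenvalue $\lambda_1$ is at least $\lambda$. Let $r\ge0$ be a unit eigenvector for $\lambda_1$. The coefficient of $q^{-it}$ in $fR$ equals $\lambda_1r(q)$ if $q\in\cM$, and it is non-negative otherwise. Thus $(f-\lambda)R$ has non-negative coefficients. So does its product with $\overline R$, and this product is real.
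\end{proof}

\begin{proposition}\label{prop:res}
Fix $0<\kappa\le1$, and let $T$ be large in terms of $n$, $\alpha$ and $\kappa$. There are $R$ and $\lambda$ as in Lemma \ref{lem:perron}, with $|\cM|\le T^\kappa$, such that
\begin{equation}\label{eq:lam1}
\lambda\gg\sqrt\kappa\,V_n.
\end{equation}
If $\Delta\ge\Delta_0$, then moreover
\begin{equation}\label{eq:lam2}
\lambda\ge\Big(1-O\Big(\frac{\log\Delta}\Delta\Big)\Big)\sqrt{2\kappa\Delta}\,E_n.
\end{equation}
Here $\Delta_0$ and the implied constants depend only on $n$ and $\alpha$.
\end{proposition}

\begin{proof}
Let $\Delta_0$ be a sufficiently large constant. Note that $\kappa^{1-\sigma}\ge\sqrt\kappa$.

\smallskip
\noindent1. \emph{The range $\Delta<\Delta_0$.} Let $\cM$ be the set of divisors of $\prod_{p\le\kappa y}p$, and let $r_0=|\cM|^{-1/2}$. Since $\pi(\kappa y)\sim\kappa\log T$, we have $|\cM|\le T^\kappa$. By Lemma \ref{lem:primes}(i),
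$$
\lambda=\frac12\sum_{p\le\kappa y}b_p\sim\frac{\kappa^{1-\sigma}V_n}{2\sqrt\Delta},
$$
which gives \eqref{eq:lam1}.

\smallskip
\noindent2. \emph{The range $\Delta\ge\Delta_0$.} Here $\sigma\le\frac34$, so $V_n\asymp\sqrt\Delta\,E_n$ and it is enough to prove \eqref{eq:lam2}. Write $u_p=\log(p/\kappa y)$, and let $P$ be the set of primes with
$$
\Delta^2\le u_p\le e^\Delta/\Delta.
$$
By the definition of $\Delta$ we have $e^\Delta\le L$ and $(\sigma-\hh)e^\Delta\le1$. For $p\in P$ it follows that $\log p=L(1+O(1/\Delta))$ and
\begin{equation}\label{eq:bp}
b_p=\big(1+O(1/\Delta)\big)(\kappa y)^{-\sigma}L^{-n}e^{-u_p/2}.
\end{equation}
The prime number theorem gives
\begin{equation}\label{eq:Sigma}
\Sigma:=\sum_{p\in P}\frac{e^{-u_p}}{u_p}=\big(1+O(1/\Delta)\big)\frac{\kappa y}L\int_{\Delta^2}^{e^\Delta/\Delta}\frac{\dd u}u=\big(\Delta-3\log\Delta+O(1)\big)\kappa\log T.
\end{equation}

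For $p\in P$ put
$$
s_p=\frac{e^{-u_p/2}}{\sqrt{2\Delta}\;u_p}.
$$
Form a random rational $q=\prod_{p\in P}p^{k_p}$ with independent exponents, where $k_p$ takes each of the values $1$ and $-1$ with probability $s_p^2$ and is $0$ otherwise. Let $\PP(q)$ be the probability of the value $q$. The random variable $-\log\PP(q)$ is a sum of independent terms, one for each $p\in P$. Since $u_p\ge\Delta^2$, the term for $p$ has mean
$$
2s_p^2\big(\log(s_p^{-2})+O(1)\big)=2s_p^2u_p\big(1+O(1/\Delta)\big),
$$
and its second moment is $O(s_p^2u_p^2)=O(Ls_p^2u_p)$. By \eqref{eq:Sigma}, the mean of $-\log\PP(q)$ is
$$
\big(1+O(1/\Delta)\big)\Sigma/\Delta\le(1-2/\Delta)\kappa\log T,
$$
and its variance is $O(L\log T)$.

Define
$$
\cM=\{q:\PP(q)\ge T^{-\kappa}\},\qquad\cM_0=\{q:\PP(q)\ge T^{-\kappa(1-1/\Delta)}\},\qquad r_0(q)=\PP(q)^{1/2}.
$$
Clearly $|\cM|\le T^\kappa$. Since $\Delta\le\log L$, Chebyshev's inequality shows that $\cM_0$ has probability at least $1-1/\Delta$ for large $T$.

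Let $p\in P$. If $q\in\cM_0$ and $k_p=0$, then $\PP(qp^{\pm1})\ge s_p^2\,\PP(q)\ge T^{-\kappa}$, because $\log(s_p^{-2})\ll L$. Counting the pairs $(q,qp)$ and $(q/p,q)$ for these $q$, we get
$$
\sum_{q:\ q,\,qp\in\cM}r_0(q)r_0(qp)\ge2s_p\Big(1-\frac1\Delta-2s_p^2\Big).
$$
Together with \eqref{eq:bp} this yields
$$
\lambda\ge\big(1-O(1/\Delta)\big)\sqrt{2/\Delta}\;(\kappa y)^{-\sigma}L^{-n}\,\Sigma.
$$
Now \eqref{eq:lam2} follows from \eqref{eq:Sigma}, since $y^{-\sigma}L^{-n}\log T=E_n$.
\end{proof}

\subsection{Estimates on dyadic intervals}

\begin{lemma}\label{lem:dyadic}
Let $g(t)=\sum_{\xi\ge0}c_\xi\cos(\xi t)$ be a positive definite polynomial with $c_0>0$. Then
$$
\int_{5X/4}^{7X/4}g(t)\dd t\ge\frac18\int_\R g(t)\,w\Big(\frac tX\Big)\dd t>0
$$
for all $X\in\{1,2,4,\dots\}$ with $O(\log(g(0)/c_0))$ exceptions. The implied constant is absolute.
\end{lemma}

\begin{proof}
The function $I(X)=\sum_\xi c_\xi/(1+X\xi)$ is non-increasing and lies between $c_0$ and $g(0)$. Also
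$$
0<\int_\R g(t)\,w\Big(\frac tX\Big)\dd t=X\sum_\xi c_\xi\,\widehat w(X\xi)\le2XI(X).
$$
The mean of $\cos(\xi t)$ over $[5X/4,7X/4]$ is $m(X\xi)$, where $m(x)=\cos(3x/2)\sin(x/4)/(x/4)$. For $x>0$,
$$
\Big|m(x)-\frac1{1+x}\Big|\ll\min\Big(x,\frac1x\Big)\ll\frac1{1+x}-\frac1{1+2x}.
$$
Hence there is an absolute constant $C\ge1$ such that
$$
\frac2X\int_{5X/4}^{7X/4}g(t)\dd t\ge I(X)-C\big(I(X)-I(2X)\big).
$$
If $X$ is exceptional, the left-hand side is less than $I(X)/2$, and so $I(2X)\le(1-\frac1{2C})I(X)$. This can happen at most $2C\log(g(0)/c_0)$ times.
\end{proof}

\section{Proof of the theorems}

\subsection{Proof of Theorem \ref{thm:main}}
We discard the values $X<T^{\varepsilon/4}$, of which there are fewer than $\frac\varepsilon2\log T$. For each remaining $X$ we take $U=X$ and $\tau=\frac15$. Given a resonator $R$, we let $\omega$ be the probability measure on $[5X/4,7X/4]$ proportional to $|R(t)|^2\dd t$. The interval appearing in the conclusion of Proposition \ref{prop:transfer} is then contained in $[X,2X]$.

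\subsubsection{The case $\sigma\le1-1/\log_3T$}
Use the kernel $K_1$ with $M=2$ and $\alpha=\hh$. By \eqref{eq:D} we have $D=\hh f+o(V_n)$. Take $R$ and $\lambda$ from Proposition \ref{prop:res} with $\kappa=c'\varepsilon$, where $0<c'\le\frac1{40}$ is a small absolute constant. Then $2|\cM|\le X^{1/5}$, so $\nu_{R,X}$ is $(X,\frac15)$-sparse.

The polynomials $|R|^2$ and $(f-\lambda/2)|R|^2$ are positive definite. Their constant terms are $1$ and at least $\lambda/2$, respectively. Their values at $0$ are at most $T^\kappa$ and $f(0)T^\kappa$, and $f(0)/\lambda\le\log T$. We apply Lemma \ref{lem:dyadic} to both. The number of exceptions is $O(\kappa\log T)$, which is at most $\frac\varepsilon2\log T$ if $c'$ is small enough.

Let $X$ be non-exceptional. Since $w\gg1$ on $[-2,2]$, the inequality for $|R|^2$ shows that $\omega\le C\nu_{R,X}$ with an absolute $C$. The inequality for $(f-\lambda/2)|R|^2$ shows that $\int f\dd\omega\ge\lambda/2$. By Proposition \ref{prop:transfer} and \eqref{eq:lam1},
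$$
\pi\sup_{X\le t\le2X}\cS(t)\ge\frac\lambda4-o(V_n)\gg_n\sqrt\varepsilon\,V_n
$$
for $T\ge T_0(n,\varepsilon)$.

\subsubsection{The case $\sigma>1-1/\log_3T$}
Here a short resonator is enough, and there are no further exceptions. Use the kernel $K_2$, with $M=2$, and take
$$
R(t)=\prod_{p\le y/L^2}\frac{1+e^{-i\theta}p^{-it}}{\sqrt2},\qquad|R(t)|^2=\prod_{p\le y/L^2}\big(1+\cos(t\log p+\theta)\big).
$$
This is a Dirichlet polynomial of length $\prod_{p\le y/L^2}p=T^{o(1)}$, so $\nu_{R,X}$ is $(X,\frac15)$-sparse. We integrate term by term. All non-zero frequencies that occur have size at least $T^{-o(1)}$. Hence $\int_\R|R(t)|^2w(t/X)\dd t=X$, and the mean of $|R|^2$ over $[5X/4,7X/4]$ is $1+O(X^{-1/2})$. In particular $\omega\le C\nu_{R,X}$ with an absolute $C$. In the same way, for every prime power $m\le(\log T)^2$,
$$
\int\cos(t\log m+\theta)\dd\omega(t)=\hh\one_{m\text{ prime},\ m\le y/L^2}+O(X^{-1/2}).
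$$
Since $\widehat w\gg1$ on $[0,\hh]$, Lemma \ref{lem:primes}(ii) gives
$$
\int D\dd\omega=\frac12\sum_{p\le y/L^2}\frac{\widehat w(\log p/(2L))}{p^\sigma(\log p)^n}+o(1)\gg_nV_n.
$$
Proposition \ref{prop:transfer} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:const}}
Fix $\kappa<1-\beta$ and an integer $M\ge2$ with $(1-1/M)\sqrt{2\kappa}>c$. Since $\kappa<\frac14$, we can fix $a$ and $\tau$ such that
$$
\max\big(\tfrac45,\ \beta+\kappa\big)<a<1,\qquad\frac\kappa a<\tau<\frac14.
$$
Let $U=T^a$, and use the kernel $K_1$ with $\alpha=\alpha(\tau)$ from Proposition \ref{prop:largeprimes}. By taking $\sigma_0$ close to $\hh$ and $T$ large, we may assume that $\Delta$ exceeds any given constant. Take $R$ and $\lambda$ from Proposition \ref{prop:res}. The measure $\nu=\nu_{R,U}$ is even and $(U,\tau)$-sparse.

Since $\widehat w\ge0$, positive definiteness gives
$$
\int_\R|R(t)|^2w\Big(\frac tU\Big)\dd t\ge U,\qquad\int f\dd\nu\ge\lambda.
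$$
We have $|R|^2\le T^\kappa$, and $w$ decays rapidly. So the sets $\{|t|<2T^\beta\}$ and $\{|t|>T/2\}$ have $\nu$-measure $O(T^{\beta+\kappa-a})$. Let $\omega$ be the normalized restriction of $\nu$ to $[2T^\beta,T/2]$. As $f$ is even and $|f|\le\log T$, we obtain
$$
\omega\le3\nu,\qquad\int f\dd\omega\ge\lambda-o(1).
$$

The coefficients of the middle sum in \eqref{eq:D} are at most $(\log T)^{-(2-\alpha)(\sigma-1/2)}L^{-n}p^{-1/2}$ in modulus. By Proposition \ref{prop:largeprimes} and the Cauchy--Schwarz inequality, the integral of that sum against $\omega$ is
$$
\ll_{M,\tau}(\log T)^{-(2-\alpha)(\sigma-1/2)}L^{-n}\Big(\frac{\log T}L\Big)^{1/2}=E_n\Big(\frac L{(\log T)^{1-\alpha}}\Big)^{\sigma-1/2}\le E_n.
$$
We now combine Proposition \ref{prop:transfer} with \eqref{eq:D} and \eqref{eq:lam2}. Since $V_n\asymp\sqrt\Delta\,E_n$, this gives
$$
\pi\sup_{T^\beta\le t\le T}\cS(t)\ge\Big(\Big(1-\frac1M\Big)\sqrt{2\kappa}-O\big(\Delta^{-1/2}\big)-o(1)\Big)\sqrt\Delta\,E_n.
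$$
The right-hand side exceeds $c\sqrt\Delta\,E_n$ when $\Delta$ and $T$ are large enough. \qed

\subsection{Proof of Corollary \ref{cor}}
Apply Theorem \ref{thm:const} with $\sigma=\hh$ and $\beta=\frac34$. Then $\sqrt\Delta\,E_n=\Psi_n(T)$, and $\Psi_n$ is eventually increasing. In view of \eqref{eq:equal}, this proves everything except the necessity of RH for $n\ge3$. If RH fails, there is a zero with $\re\rho>\hh$ and $\gamma>0$. Lemma \ref{lem:dec} and \eqref{eq:triv} then give $S_n(t)\ge c''t^{n-2}-O(\log t)$ for some $c''>0$, so $S_n(t)$ is eventually positive. \qed

\end{document}
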